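\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}

\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Br}{Br}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\tG}{\tilde{\mathbf{G}}}
\newcommand{\tM}{\tilde{\mathbf{M}}}

\begin{document}

\title{Morita equivalence classes of $2$-blocks\\ with abelian defect groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every abelian $2$-group $D$ we classify the blocks with defect group $D$ up to basic Morita equivalence, over a complete discrete valuation ring with algebraically closed residue field. Each class contains an explicit block of an odd order extension of a direct product of an abelian $2$-group and groups $SL_2(2^n)$ and $J_1$. It follows that Brou\'e's abelian defect group conjecture holds for the prime two, in Rickard's splendid form.
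\end{abstract}

\section{Introduction}

In this paper $\cO$ is a complete discrete valuation ring of characteristic zero whose residue field $k$ is algebraically closed of characteristic two. We suppose that $\cO$ has enough roots of unity for the finite groups that occur. Blocks are defined over $\cO$ unless we say otherwise.

Our aim is to list the blocks with a given abelian defect group $D$, with no restriction on $D$ or on fusion. There are finitely many Morita equivalence classes for each $D$ by~\cite{eel}, and the description in~\cite{ekks} of the blocks of quasisimple groups has led to complete lists when $D$ is small. After the Klein four case~\cite{li94,cekl}, Eaton treated the elementary abelian groups of orders $8$ and $16$ in~\cite{ea16,ea19}. Ardito treated order $32$ in~\cite{ar21} and the principal blocks for order $64$ in~\cite{ar20}, and the abelian groups of rank at most four are dealt with in~\cite{wzz,el18,el23}. In unbounded rank there are results under extra hypotheses: that $D$ has no direct factor of order two~\cite{zz}, that the inertial quotient has prime order~\cite{zhz}, or that the hyperfocal subgroup is a Klein four group~\cite{hzz}. Brou\'e's conjecture is known in these cases (see~\cite{as} for order $32$), and for all principal $2$-blocks by~\cite{cr}.

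The classifications in small rank pass to overgroups of odd index by means of Picard groups, which are known only for particular blocks. They also lose track of the sources of the bimodules involved. We work throughout with \emph{basic} Morita equivalences, that is, those induced by bimodules with endopermutation source. Then only the basic part of a Picard group is needed, and this can be found uniformly. In return, the equivalences for quasisimple groups and their extensions by $2$-groups have to be basic, and to this end we show that the Bonnaf\'e--Rouquier equivalences are. The treatment of crossed products goes back to K\"ulshammer~\cite{ku95} and is used in~\cite{ea19}. Our reduction to components, and our handling of nilpotent covered components, follow Zhang and Zhou~\cite{zz}.

We need some definitions in order to state the result. Let $B$ be a block of $\cO G$ with abelian defect group $D$ and maximal subpair $(D,e)$. The \emph{inertial quotient} $E=N_G(D,e)/C_G(D)$ is a subgroup of $\Aut(D)$ of odd order. The Brauer correspondent of $B$ in $N_G(D)$ has source algebra $\cO_\kappa(D\rtimes E)$, where $\kappa\in H^2(E,k^\times)$ is the \emph{K\"ulshammer--Puig class} of $B$ (see~\cite[6.14]{li18}).

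A \emph{marking} of $D$ is a set $\Sigma=\{E_1,\dots,E_t\}$ of subgroups of $\Aut(D)$, with $t\geq 0$, for which there is a decomposition $D=Q\times P_1\times\cdots\times P_t$ as follows. Each $E_i$ stabilizes $P_i$ and centralizes the other factors, and either
\begin{itemize}
\item[(a)] $P_i\cong (C_2)^n$ with $n\geq 2$ and $E_i$ is generated by a Singer cycle, in which case we put $S_i=SL_2(2^n)$; or
\item[(b)] $P_i\cong (C_2)^3$ and $E_i\cong C_7\rtimes C_3$, in which case we put $S_i=J_1$.
\end{itemize}
The decomposition is determined by $\Sigma$. Put
\[E_\Sigma=E_1\times\cdots\times E_t,\qquad N_\Sigma=Q\times S_1\times\cdots\times S_t,\]
and identify $D$ with a Sylow $2$-subgroup of $N_\Sigma$ having normalizer $D\rtimes E_\Sigma$. Let $\Phi\leq\Aut(N_\Sigma)$ be generated by $\Aut(Q)$, the field automorphisms of the $S_i$ and the permutations of isomorphic $S_i$, chosen to normalize $D$ and $E_\Sigma$. Then $\Aut(N_\Sigma)=\Inn(N_\Sigma)\rtimes\Phi$, and $\Phi$ acts faithfully on $D$. A Singer cycle has normalizer $\Gamma L_1(2^n)$ in $GL_n(2)$, and $C_7\rtimes C_3$ is self-normalizing in $GL_3(2)$. Hence the stabilizer of $\Sigma$ in $\Aut(D)$ is $E_\Sigma\rtimes\Phi$.

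A \emph{datum} on $D$ is a triple $(E,\Sigma,\alpha)$, where $\Sigma$ is a marking, $E\leq\Aut(D)$ is a group of odd order which contains the $E_i$ and permutes them by conjugation, and $\alpha\in H^2(E/E_\Sigma,k^\times)$. Then $E=E_\Sigma\rtimes X$ with $X=E\cap\Phi$, and we put $G(E,\Sigma)=N_\Sigma\rtimes X$. Choose a central extension $\hat X$ of $X$ by a cyclic group $Z$ of odd order, and $\zeta\in\Irr(Z)$, such that $\cO\hat Xe_\zeta\cong\cO_\alpha X$. Define
\[B(E,\Sigma,\alpha)\]
to be the block of $N_\Sigma\rtimes\hat X$ covering $\zeta$ and the principal block of $N_\Sigma$. There is only one such block, since the centralizer of $D$ is $D\times Z$. Every element of $E_\Sigma\rtimes\Phi$ is induced by an automorphism of $N_\Sigma$, so the identifications made are immaterial, and data which are conjugate under $\Aut(D)$ give basic Morita equivalent blocks.

\begin{theorem}\label{main}
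Let $G$ be a finite group and let $B$ be a block of $\cO G$ with abelian defect group $D$. Then $B$ is basic Morita equivalent to $B(E,\Sigma,\alpha)$ for precisely one $\Aut(D)$-conjugacy class of data $(E,\Sigma,\alpha)$ on $D$. The datum may be chosen so that $E$ is the inertial quotient of $B$ and the inflation of $\alpha$ to $E$ is its K\"ulshammer--Puig class.
\end{theorem}

A Rickard complex between blocks with a common defect group $D$ is \emph{splendid} if its terms are relatively $\Delta D$-projective $2$-permutation modules.

\begin{corollary}\label{broue}
Every $2$-block of $\cO G$ with abelian defect group $D$ is splendidly Rickard equivalent to its Brauer correspondent in $\cO N_G(D)$. In particular, Brou\'e's abelian defect group conjecture holds for the prime two.
\end{corollary}

\begin{remarks}
(i) For $D=(C_2)^4$ the inertial quotients $1$, $(C_3)_1$, $(C_3)_2$, $C_5$, $C_7$, $C_3\times C_3$, $C_{15}$ and $C_7\rtimes C_3$, in the notation of~\cite{ea19}, carry respectively $1,2,1,1,2,4,2$ and $3$ classes of data. These give the sixteen blocks of~\cite[Theorem 1.1]{ea19}. Corollary~\ref{broue} supplies the splendid equivalences left open there and in~\cite{el23}.

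(ii) The uniqueness in Theorem~\ref{main} refers to basic Morita equivalence. Our list meets every ordinary Morita equivalence class, but we do not exclude in general that two of its members are related by a Morita equivalence which is not basic. Nor do we determine the endopermutation sources.

(iii) The proof depends on the classification of finite simple groups.
\end{remarks}

Section~\ref{prelim} contains the general results on basic Morita equivalences that we need. In Section~\ref{crossed} we study the blocks $B(E,\Sigma,\alpha)$ and extensions of odd index. Section~\ref{quasi} deals with extensions of quasisimple groups by $2$-groups, and Section~\ref{proof} contains the proofs of Theorem~\ref{main} and Corollary~\ref{broue}.

\section{Preliminary results}\label{prelim}

We use the same symbol for a block and its idempotent, and regard $k^\times$ as a subgroup of $\cO^\times$. If $N\lhd G$ has index a power of two and $b$ is a $G$-stable block of $N$, then $b$ is also a block of $G$. Its defect groups $D$ satisfy $G=ND$, and $D\cap N$ is a defect group for the block $b$ of $N$. Nilpotency of a block is unaffected by passing between a group and a normal subgroup of $2$-power index, by the Fong--Reynolds correspondence, and by factoring out a central $2$-subgroup. A general reference is~\cite{li18}.

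Bimodules for blocks of $G$ and $G'$ are regarded as $G\times G'$-modules. Call a subgroup of $G\times G'$ \emph{diagonal} if it meets $G\times1$ and $1\times G'$ trivially. For an isomorphism $\varphi$ between subgroups of $G$ and $G'$, write $\Delta\varphi$ for its graph.

\begin{proposition}\label{puig}
Let $M$ induce a Morita equivalence between blocks $B$ of $G$ and $B'$ of $G'$.

(i) The equivalence is basic if and only if the vertices of $M$ are diagonal. A vertex is then $\Delta\varphi$ for an isomorphism $\varphi:D\to D'$ of defect groups.

Suppose further that $M$ is basic and that $D$ is abelian.

(ii) For suitable maximal subpairs, $\varphi$ transports the inertial quotient and the K\"ulshammer--Puig class of $B$ to those of $B'$. For each $R\leq D$, the associated blocks of $kC_G(R)$ and $kC_{G'}(\varphi(R))$ are Morita equivalent.

(iii) Identifying $D$ with $D'$ by $\varphi$, the blocks $k\otimes B$ and $k\otimes B'$ are splendidly Rickard equivalent.
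\end{proposition}

\begin{proof}
Parts (i) and (ii) are due to Puig~\cite[7.4, 7.6, 7.7.4]{pu99}; see also~\cite{hu24}. Part (iii) is also known (see~\cite{hu26}), and we recall the argument. By~\cite[9.11.5]{li18} it suffices that the source $W$ of $k\otimes M$ has an endosplit $2$-permutation resolution which is stable under the inertial quotient $E$. By Dade~\cite{da78} the class of $W$ is a combination of relative syzygies $\Omega_{D/R}$. The coefficients are unique, being read modulo $2$ when $D/R$ is cyclic and omitted when $|D/R|\leq2$. As $W$ is $E$-stable, they may be taken constant on $E$-orbits. The corresponding tensor product of the complexes $k(D/R)\to k$ and their duals has a summand as required, as in~\cite[7.2]{ri96}.
\end{proof}

By (i) and Mackey's formula, composites, inverses and tensor products of basic equivalences are basic, as are their twists by linear characters.

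\begin{lemma}\label{descent}
Let $M$ induce a basic Morita equivalence between blocks $B$ of $G$ and $B'$ of $G'$, with vertex $\Delta\varphi$ for $\varphi:D\to D'$.

(i) Let $N\lhd G$ and $N'\lhd G'$ with $G/N$ abelian, $G=ND$, $G'=N'D'$ and $\varphi(D\cap N)=D'\cap N'$. Then a summand of the restriction of $M$ induces a basic Morita equivalence between the blocks of $N$ and $N'$ covered by $B$ and $B'$.

(ii) Let $Z\leq D\cap Z(G)$ with $\varphi(Z)\leq Z(G')$. Then $\Delta=\{(z,\varphi(z)):z\in Z\}$ acts on $M$ by scalars. If it acts trivially, then the blocks of $G/Z$ and $G'/\varphi(Z)$ dominated by $B$ and $B'$ are basic Morita equivalent.
\end{lemma}

\begin{proof}
(i) The subgroup $(N\times N')\Delta\varphi$ is normal of $2$-power index in $G\times G'$ and contains a vertex of $M$. By Green's indecomposability theorem $M$ is induced from a module $M_0$ for this subgroup. So $M$ is a bimodule graded by $G/N\cong G'/N'$, with identity component $M_0$. Comparing identity components in $B\cong\End_{B'}(M)$ and $B'\cong\End_B(M)^{\rm op}$ shows that $M_0$ induces a Morita equivalence between the blocks of $N$ and $N'$. Its vertices are diagonal by Mackey's formula.

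(ii) The group $\Delta$ is central in $G\times G'$, so acts on $M$ through $Z(B')$. Hence each indecomposable $G'$-summand $M_j$ of $M$ is a module for $Z\times G'=\Delta\times G'$. By Mackey's formula it is relatively $\Delta$-projective, so it is the outer tensor product of a $\Delta$-lattice and a projective $G'$-module. The lattice has rank one because $M_j$ is indecomposable for $G'$. Thus $M$ is the direct sum of its $\Delta$-eigenspaces. These are sub-bimodules, so there is only one.

If the action is trivial, then the ideals of $B$ and $B'$ generated by the augmentation ideals of $Z$ and $\varphi(Z)$ correspond under $M$. So $M\otimes_{\cO\varphi(Z)}\cO$ induces a Morita equivalence between the quotient blocks. It is a summand of a module induced from the diagonal subgroup $\Delta\varphi/\Delta$.
\end{proof}

\begin{proposition}[{\cite[2.1, 2.5]{el23}}]\label{index2}
Let $B$ be a block of $G$ with abelian defect group $D$, covering a $G$-stable block $b$ of a normal subgroup $N$ with $G=ND$. Then $D$ acts on $b$ by inner automorphisms, and $B$ and $b$ have isomorphic inertial quotients.
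\end{proposition}

The next lemma is a variant of a standard argument in the Clifford theory of blocks.

\begin{lemma}\label{inner}
Let $N\leq N_1$ be normal subgroups of $H$ with $[N_1:N]$ odd, and let $H=N_1R$ for a $2$-subgroup $R$. Let $b$ be an $H$-stable block of $N$ on which $N_1$ acts by inner automorphisms, and let $c$ be an $H$-stable block of $N_1$ covering $b$. Then the block $c$ of $H$ is basic Morita equivalent to the block $b$ of $NR$.
\end{lemma}

\begin{proof}
Consider the units of $\cO N_1b$ which are homogeneous for the grading by $N_1/N$ and centralize $\cO Nb$. They form a central extension $U$ of $N_1/N$ by $Z(b)^\times=k^\times\times(1+J(Z(b)))$. The second factor is uniquely divisible by every odd integer, so has a unique complement $U_0/k^\times$ in $U/k^\times$. The span $T$ of $U_0$ is an $H$-stable twisted group algebra of $N_1/N$, and $\cO N_1b=T\otimes\cO Nb$. Hence $c\in T$, and $Tc=\End_\cO(W)$ for some $W$ of odd rank.

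The action of the $2$-group $NR/N$ on $Tc$ therefore lifts to a homomorphism $\rho:NR/N\to GL(W)$. The elements $\rho(x)^{-1}x$ for $x\in NR$ centralize $Tc$, and comparison of ranks gives an isomorphism
\[\cO Hc\cong\End_\cO(W)\otimes\cO(NR)b\]
taking $xc$ to $\rho(x)\otimes xb$. The restriction to $NR\times NR$ of the resulting Morita bimodule $W\otimes\cO(NR)b$ is a summand of the module induced from $W$ on $\Delta(NR)$. Since $[H:NR]$ is odd, its vertices are diagonal.
\end{proof}

The following is essentially due to Brauer.

\begin{lemma}\label{parity}
Under a Morita equivalence over $k$ between $2$-blocks whose defect groups are Sylow subgroups, corresponding simple modules have dimensions of the same parity.
\end{lemma}

\begin{proof}
Let $C$ be the Cartan matrix of such a block $B$ of $G$. Its largest elementary divisor is $2^d=|G|_2$, so $2^dC^{-1}$ is integral and is nonzero modulo $2$. Its entries are
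\[\langle\phi,\psi\rangle=\frac{2^d}{|G|}\sum_{g\text{ of odd order}}\phi(g)\psi(g^{-1}),\]
for irreducible Brauer characters $\phi,\psi$ of $B$. The central characters of the $\chi\in\Irr(B)$ agree modulo $J(\cO)$, so $\langle\chi,\psi\rangle\equiv\chi(1)f(\psi)$ with $f$ independent of $\chi$. By linearity and symmetry $\langle\phi,\psi\rangle\equiv\phi(1)\psi(1)$ modulo $2$. Hence the parity of $\phi(1)$ is determined by $C$.
\end{proof}

Our last preliminary result rests on the local computation of Bonnaf\'e, Dat and Rouquier~\cite{bdr}.

\begin{proposition}\label{br}
Let $\bG$ be a connected reductive group in odd characteristic with Frobenius endomorphism $F$, and let $s\in\bG^{*F}$ be semisimple of odd order. Let $\bM$ be an $F$-stable Levi subgroup whose dual contains $C_{\bG^*}(s)$. The bimodule $M$ of~\cite{br} which induces a Morita equivalence between $\cO\bG^Fe_s$ and $\cO\bM^Fe_s$ is relatively $\Delta\bM^F$-projective, and $\Delta Z(\bG)^F$ acts trivially on it. In particular, corresponding blocks are basic Morita equivalent and have a common defect group.
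\end{proposition}

\begin{proof}
The module $M$ is the only nonzero cohomology group of $C=G\Gamma_c(\mathbf Y,\cO)^{\rm red}e_s$, where $\mathbf Y$ is a Deligne--Lusztig variety. The group $\Delta Z(\bG)^F$ acts trivially on $\mathbf Y$. We use three facts from~\cite{bdr}.
\begin{itemize}
\item The terms of the bounded complex $C$ are relatively $\Delta\bM^F$-projective $2$-permutation modules (Corollary 3.8).
\item For each $2$-subgroup $R\leq\bM^F$, the Brauer quotient of $C$ at $\Delta R$ has cohomology in at most one degree. This is shown in Section 7 there, in proving that $C$ is a Rickard complex.
\item A bounded complex of $2$-permutation modules, all of whose Brauer quotients have cohomology concentrated in degree zero, is homotopy equivalent to its $H^0$ (Lemma A.3). This passes from $k$ to $\cO$ because contractible summands lift.
\end{itemize}
The Brauer quotient of $C$ vanishes at $2$-subgroups not conjugate to some $\Delta R$. Brauer quotients of $2$-permutation modules commute with tensor products and duals. So the third fact applies to $C\otimes_\cO C^*$, and $M\otimes_\cO M^*$ is a summand of its term of degree zero. Hence $M\otimes_\cO M^*$ is relatively $\Delta\bM^F$-projective. So is $M$, being a summand of $M\otimes_\cO M^*\otimes_\cO M$. Now apply Proposition~\ref{puig}(i).
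\end{proof}

\section{Crossed products and Picard groups}\label{crossed}

We begin with the uniqueness part of Theorem~\ref{main}.

\begin{proposition}\label{unique}
The block $B(E,\Sigma,\alpha)$ has defect group $D$, inertial quotient $E$, and K\"ulshammer--Puig class the inflation of $\alpha$. If a basic Morita equivalence between $B(E,\Sigma,\alpha)$ and $B(E',\Sigma',\alpha')$ has vertex $\Delta\varphi$ with $\varphi\in\Aut(D)$, then $\varphi$ carries the first datum to the second.
\end{proposition}

\begin{proof}
Put $\hat G=N_\Sigma\rtimes\hat X$. The first statement holds because $N_{\hat G}(D)=(D\rtimes E_\Sigma)\rtimes\hat X$. Inflation from $E/E_\Sigma$ to $E$ is injective, since the extension splits. So by Proposition~\ref{puig}(ii) it remains to recover $\Sigma$ from $E$ and the local blocks.

For $R\leq D$, the associated block of $kC_{\hat G}(R)$ has the Sylow subgroup $D$ as a defect group. Call $R$ \emph{singular} if this block has a simple module of even dimension. By Proposition~\ref{puig}(ii) and Lemma~\ref{parity}, $\varphi$ preserves singularity.

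The block in question covers the principal block of the normal subgroup
\[C_{N_\Sigma}(R)=Q\times\prod_iC_{S_i}(R_i)\]
of odd index, where $R_i$ is the projection of $R$ to $P_i$. By Clifford theory, $R$ is singular if and only if the principal block of some $C_{S_i}(R_i)$ has a simple module of even dimension. We have $C_{S_i}(R_i)=P_i$ except in two cases: it is $S_i$ if $R_i=1$, and it is $C_2\times A_5$ if $S_i=J_1$ and $|R_i|=2$. In these cases such a module exists. So the maximal singular subgroups are $C_D(E_i)$ for $E_i$ of type (a), and $C_D(E_i)\times\langle v\rangle$ with $1\neq v\in P_i$ for $E_i$ of type (b).

For such a subgroup $R$, the group $C_E(R)$ acts faithfully on $P_i$ and normalizes $E_i$. In type (a) it lies between $E_i$ and $\Gamma L_1(2^n)$, so $E_i$ is its only cyclic subgroup of order $2^n-1$. In type (b) it is the stabilizer of $v$ in $E_i$, of order three. In both cases $C_E(R)$ has a unique cyclic subgroup $T_R$ of order $[D:R]-1$. The groups $T_R$ belonging to different $i$ commute. The seven belonging to an $E_i$ of type (b) generate $E_i$, and no two of them commute. So the $E_i$ are the groups generated by the connected components of the non-commuting graph on the $T_R$.
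\end{proof}

\begin{lemma}\label{normalform}
Suppose that $N=N_\Sigma$ is a normal subgroup of odd index in $G$. Then every block of $G$ covering the principal block $b_0$ of $N$ is basic Morita equivalent to some $B(E,\Sigma,\alpha)$.
\end{lemma}

\begin{proof}
The preimage of $\Phi$ in $G$ supplements $N$ and meets it in $Q$. By the Schur--Zassenhaus theorem $G=N\rtimes Y$, where $Y$ has odd order and acts through $\Phi$. Let $O$ be the kernel of this action, and put $X=Y/O$. By the Fong--Reynolds correspondence, which is basic, we may suppose that the block covers a $G$-stable $\theta\in\Irr(O)$. Then $\cO Ye_\theta\cong S\otimes\cO_\alpha X$ for some $\alpha$, where $S=\cO Oe_\theta$ is a matrix algebra centralized by $N$. Hence
\[\cO Ge_\theta b_0\cong S\otimes B(E_\Sigma\rtimes X,\Sigma,\alpha)\]
as interior $N$-algebras. This gives a Morita equivalence with diagonal vertex.
\end{proof}

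We say that a block is \emph{good} if it is basic Morita equivalent to the principal block of a group $G(E,\Sigma)$ with $E/E_\Sigma$ abelian. Nilpotent blocks with abelian defect groups are good.

\begin{lemma}\label{closure}
(i) Tensor products of good blocks are good.

(ii) If a good block of $G$ covers a $G$-stable block $b$ of a normal subgroup $N$ of $2$-power index, then $b$ is good.

(iii) If $Z\leq Z(G)$, then a block of $G/Z$ dominated by a good block of $G$ is good.
\end{lemma}

\begin{proof}
Part (i) is clear. For the others, let $M$ be a basic equivalence with the principal block of $H=G(E,\Sigma)$, and identify defect groups by means of a vertex. Put $D_1=C_D(E)$. Then $D=[D,E]\times D_1$ and $H=H_0\times D_1$, where $H_0$ is the corresponding group for $[D,E]$.

In (ii) the quotient $G/N$ is abelian, so $[D,E]\leq N$. Apply Lemma~\ref{descent}(i) with $N'=H_0\times(D_1\cap N)$.

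In (iii), factoring out $O_{2'}(Z)$ does not change the block algebra, so let $Z$ be a $2$-group. Then $Z\leq D_1$. Every linear character of $Z$ extends to $H$. After twisting $M$ by such a character, Lemma~\ref{descent}(ii) gives a basic equivalence with the principal block of $H_0\times D_1/Z$.
\end{proof}

We now find the basic part of the Picard group of a good block.

\begin{proposition}\label{picard}
Let $A$ be the principal block of $H=G(E,\Sigma)$, where $E/E_\Sigma$ is abelian. For $\lambda\in\Hom(H,\cO^\times)$ and $\sigma\in\Aut(H)$, let $\theta_{\lambda,\sigma}$ be the automorphism of $A$ induced by $h\mapsto\lambda(h)\sigma(h)$.

(i) Every basic Morita self-equivalence of $A$ is induced by some $\theta_{\lambda,\sigma}$.

(ii) If $\theta_{\lambda,\sigma}$ is inner, then $\lambda=1$ and $\sigma$ is inner.
\end{proposition}

\begin{proof}
Since $A$ is the only block covering the principal block of $N_\Sigma$, it is stable under multiplication by linear characters. So $\theta_{\lambda,\sigma}$ is defined.

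(i) Let $M$ be such an equivalence, with vertex $\Delta\varphi$. By Proposition~\ref{unique}, $\varphi$ lies in $E_\Sigma\rtimes\Phi$ and normalizes $E$. Its component in $\Phi$ normalizes $X=E\cap\Phi$, so $\varphi$ extends to an automorphism of $H$. Composing with the inverse, we may suppose that $M$ has vertex $\Delta D$. Let $W$ be a source.

The nontrivial simple modules in the principal blocks of $SL_2(2^n)$ and $J_1$ have even dimension. Hence a simple $A$-module of odd dimension has $N_\Sigma$ in its kernel, and has dimension one because $X$ is abelian. By Lemma~\ref{parity}, $M\otimes_A\cO$ has rank one. After twisting by a linear character we may suppose that $M\otimes_A\cO\cong\cO$.

Now $M$ is a summand of $\Ind_{\Delta D}^{H\times H}W$, so $\cO$ is a summand of $\Ind_D^HW$. Thus $W\cong\cO$. So $M$ is a trivial source module with vertex $\Delta D$ which maps onto the trivial module, that is, it is the Scott module for $\Delta D$. The same is true of $A$, so $M\cong A$.

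(ii) An inner automorphism fixes the trivial module, so $\lambda=1$. We may modify $\sigma$ by inner automorphisms of $H$, and so suppose that it normalizes $D$. The bimodule ${}_\sigma A\cong A$ has vertices $\Delta(\sigma|_D)$ and $\Delta D$, so $\sigma|_D\in E$ and we may suppose that $\sigma$ centralizes $D$. As $C_{\Aut(S_i)}(P_i)=P_i$, we may even suppose that $\sigma$ centralizes $N_\Sigma$. Then $h\mapsto\sigma(h)h^{-1}$ is a $1$-cocycle from $X$ to $C_H(N_\Sigma)=Q$. It is a coboundary since $|X|$ is odd.
\end{proof}

\begin{proposition}\label{odd}
Let $H\lhd G$ have odd index and let $c$ be a $G$-stable good block of $H$. Then every block of $G$ covering $c$ is basic Morita equivalent to some $B(E,\Sigma,\alpha)$.
\end{proposition}

\begin{proof}
Let $M$ induce a basic equivalence between $c$ and the principal block $A$ of a group $H'$ as in Proposition~\ref{picard}. Then $\tilde M=\cO G\otimes_{\cO H}M$ induces a Morita equivalence between $\cO Gc$ and $\Lambda=\End_{\cO G}(\tilde M)^{\rm op}$. The algebra $\Lambda$ is strongly $G/H$-graded, with $\Lambda_1=A$ and
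\[\Lambda_{gH}\cong M^*\otimes_{\cO H}\cO(gH)c\otimes_{\cO H}M.\]
Each component is a composite of three basic equivalences. By Proposition~\ref{picard}(i), it contains a unit acting on $A$ as some $\theta_{\lambda,\sigma}$. We show that the crossed product $\Lambda$ is a sum of blocks of a suitable finite group.

As $O_{2'}(H')=1$, the group $H'$ embeds in $A^\times$. It meets the scalars trivially, since $A$ contains the trivial module. Let $\Gamma$ be the group of all homogeneous units of $\Lambda$ which act on $A$ as some $\theta_{\lambda,\sigma}$. It maps onto $G/H$, and by Proposition~\ref{picard}(ii) the kernel is $Z(A)^\times H'$. Let $\mu\leq\cO^\times$ be the group of $|H'|$-th roots of unity. Then $\mu H'$ and $k^\times\mu H'$ are normal in $\Gamma$.

The group $Z(A)^\times H'/k^\times\mu H'$ is the quotient of $1+J(Z(A))$ by a finite $2$-group, so is abelian and uniquely divisible by $[G:H]$. Hence it has a complement $\Gamma_0/k^\times\mu H'$ in $\Gamma/k^\times\mu H'$. Now $\Gamma_0/\mu H'$ is a central extension of $G/H$ by a copy of $k^\times$, so has a finite subgroup mapping onto $G/H$. Its preimage is a finite group $G''\leq\Gamma$ with $G''\cap A=Z\times H'$, where $Z$ is a group of scalars.

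A Sylow $2$-subgroup of $G''$ is $O_2(Z)\times D$. By Gasch\"utz's theorem $G''=O_2(Z)\times G'$ for some $G'$. Then
\[G'\cap A=O_{2'}(Z)\times H'',\qquad H''=\{\lambda(h)h:h\in H'\},\]
for a linear character $\lambda$ of $H'$ of $2$-power order. Let $f$ be the product of the principal block of $H''$ and the idempotent of the natural character of $O_{2'}(Z)$. The inclusion of $G'$ in $\Lambda^\times$ induces an isomorphism $\cO(G'\cap A)f\cong A$, and so a graded isomorphism $\cO G'f\cong\Lambda$.

The subgroup $H\times H''$ has odd index in $G\times G'$. The restriction of $\tilde M$ to it is a sum of twists of $M$ by automorphisms of $H$ and by $\lambda$. Hence each block of $\cO Gc$ is basic Morita equivalent to a block of $\cO G'f$. Finally, $O^{2'}(H'')$ is a group of the form $N_\Sigma$ and is normal of odd index in $G'$, so Lemma~\ref{normalform} applies.
\end{proof}

\section{Extensions of quasisimple groups}\label{quasi}

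Call a quasisimple group \emph{generic} if it is a central quotient of $\bG^F$, where $\bG$ is simple and simply connected in odd characteristic and $F$ is a Frobenius endomorphism defining an $\mathbb F_q$-structure. The Ree groups are thus excluded. The exceptional part of a Schur multiplier in odd characteristic is a $3$-group, so $L$ is generic if and only if $L/O_2(L)$ is. We use~\cite[Sections 2.5 and 6.1]{gls} and~\cite{atlas} for automorphisms and multipliers. The following proposition gathers the results on particular blocks that we quote.

\begin{proposition}\label{quoted}
(i) \cite{li94,cekl} A block with Klein four defect group is source algebra equivalent to the principal block of $C_2\times C_2$, $A_4$ or $A_5$.

(ii) \cite[1.6, 1.7]{kmn} The principal blocks of the groups ${}^2G_2(q)$, and the block of $Co_3$ of defect three, are source algebra equivalent to the principal block of $\Aut(SL_2(8))$.

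(iii) \cite[4.3]{pu11} If a block with abelian defect groups is covered by a nilpotent block, then it is basic Morita equivalent to its Brauer correspondent.

(iv) \cite[Theorem 6.1 and its proof]{ekks} Let $L$ be quasisimple and not generic, with $O_2(L)=1$. Let $b$ be a non-nilpotent block of $L$ with abelian defect group $P$. Then $b$ is as in (ii), or is the principal block of $SL_2(2^n)$ or $J_1$, or else $P$ is a Klein four group and $L/Z(L)$ is an alternating, sporadic or Ree group or one of $\Omega_7(3)$, $G_2(3)$ and $U_4(3)$.

(v) \cite[Lemma 5.2]{ekks}, \cite{en,km} Let $\bG$ be simply connected of type $G_2$, $F_4$, $E_6$, $E_7$ or $E_8$ in odd characteristic. Let $c$ be an isolated $2$-block of $\bG^F$ whose defect groups are abelian modulo $Z(\bG^F)$. Then either $c$ has defect zero, or $\bG$ has type $E_7$, $q\equiv\pm3\pmod 8$, and $c$ is unipotent with defect group $Q_8$. In the latter case the corresponding block of the adjoint group has dihedral defect groups of order $8$.
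\end{proposition}

Note that the blocks in (i) and (ii), and the principal blocks of $SL_2(2^n)$ and $J_1$, are good.

\begin{proposition}\label{component}
Let $R$ be a $2$-group acting on a quasisimple group $L$ and stabilizing a block $b$ of $L$. If the block $B$ of $G=L\rtimes R$ covering $b$ has abelian defect groups, then it is good.
\end{proposition}

\begin{proof}
Let $D$ be a defect group of $B$ and put $P=D\cap L$, so that $G=LD$. We may suppose that $b$ is not nilpotent. Put $C=O_2(C_G(L))$. Then $C\leq D\cap Z(G)$ and $C_G(L)=CZ(L)$. We begin with three observations.

\medskip
(1) \emph{If $G$ induces only inner automorphisms on $L$ and $b$ is good, then $B$ is good.} Indeed $G$ is then a central quotient of $L\times C$, and Lemma~\ref{closure} applies.

\medskip
(2) \emph{Let $L\lhd Y$ with $Y/L$ a $2$-group, and suppose that every automorphism of $L$ induced by $Y$ is induced by $G$. Then a defect group $D_Y$ of the block $b$ of $Y$ centralizes $D_Y\cap L$.} After conjugation in $L$, both $D$ and $D_Y$ normalize the same maximal $b$-subpair $(P,e)$, and $D_Y\cap L=P$. Each element of $D_Y$ acts on $L$ as an element of $N_G(P,e)=N_L(P,e)D$ does. This group induces a group of odd order on $P$.

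\medskip
(3) \emph{If $P/O_2(L)$ is a Klein four group, then $b$ is good.} As $b$ is not nilpotent, $P=V\times O_2(L)$, where $V$ is the hyperfocal subgroup. By~\cite[Theorem 1.8]{pu00}, a source algebra of $b$ is the direct sum of the $A_0z$ for $z\in O_2(L)$, where $A_0$ is a subalgebra containing $V$. So it is $A_0\otimes\cO O_2(L)$, and $A_0$ is a source algebra of the dominated block of $L/O_2(L)$. Apply Proposition~\ref{quoted}(i).

\medskip
\emph{Groups which are not generic.}
Factor out the kernel of $b$ on $O_{2'}(Z(L))$, and suppose that the resulting group $L$ is not generic. Apply Proposition~\ref{quoted}(iv) to $\bar L=L/O_2(L)$. If the block of $\bar L$ is as in Proposition~\ref{quoted}(ii), or is the principal block of $SL_2(2^n)$ or $J_1$, then $L=\bar L$ and $b$ is good. Here $D$ induces inner automorphisms, either because $|\Out(L)|$ is odd or because $D$ centralizes a Sylow $2$-subgroup of $SL_2(2^n)$. So (1) applies.

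Otherwise $b$ is good by (3), and we must show that $D$ induces inner automorphisms. For this we may factor out $O_2(L)$, so that $P$ is a Klein four group.

Suppose that $Z(L)\neq1$, so that it has order three. If $L/Z(L)$ is $A_6$ or $U_4(3)$, then the centralizer of any involution of $L$ contains a Sylow $2$-subgroup, and its generalized Fitting subgroup is the product of $Z(L)$ and a $2$-group. Every block then has defect zero or full defect, a contradiction. In the other cases outer automorphisms invert $Z(L)$, so do not stabilize $b$.

Suppose that $L$ is simple. Ree groups have outer automorphism groups of odd order. If $L=A_n$, where $n\geq7$, then the block of $S_n$ covering $b$ has dihedral defect groups of order $8$, and (2) applies. The sporadic groups having both an outer automorphism and a block with Klein four defect groups are $M_{12}$, $J_2$, $HS$ and $Fi_{24}'$, by~\cite{la}. In each case the outer automorphism interchanges two irreducible characters of the block~\cite{atlas}. By Proposition~\ref{index2} it is not induced by $D$.

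\medskip
\emph{Generic groups.}
Replacing $L$ by a central extension of odd degree does not change the block algebras. So let $L=\bG^F/Z$ with $Z$ a $2$-group, and let $\hat b$ be the block of $\bG^F$ dominating $b$. Take a regular embedding $\bG\leq\tG$. In types $A$ and $E_6$ we take the usual one, for which $\tG^F/\bG^F$ is cyclic and the action of $\Aut(\bG^F)$ extends to $\tG^F$; in type $A$ we have $\tG=GL_n$. In the other types $Z(\bG)$ is a $2$-group, so
\begin{equation}\label{split}
\tG^F=G_0\times Z_0,
\end{equation}
where $Z_0$ is central of odd order and $G_0/\bG^F$ is a $2$-group.

The blocks of $\tG^F$ covering $\hat b$ are permuted transitively by the linear characters of $\tG^F/\bG^F$ of odd order. Let $\tilde b$ be one of them. As their number is odd, in types $A$ and $E_6$ we may take $\tilde b$ to be $R$-stable. Let $s\in\tG^{*F}$ be its semisimple label, of odd order, and let $\tM$ be dual to the smallest Levi subgroup containing $C_{\tG^*}(s)$. By Proposition~\ref{br}, $\tilde b$ is basic Morita equivalent to a block $\tilde c$ of $\tM^F$, and the two have a common defect group $\tilde P$. After conjugation in $\tG^F$ we may suppose that $\tilde P$ stabilizes $\hat b$ and is a defect group for the block $\hat b$ of $\bG^F\tilde P$. In particular $(\tilde P\cap\bG^F)/Z\cong P$ is abelian.

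The derived subgroup of $\tM$ is simply connected. Write $[\tM,\tM]^F=K_1\times\cdots\times K_u$, with one factor for each $F$-orbit of simple components. Then $\tilde P\cap K_j$ is a defect group of an isolated block $c_j$ of $K_j$, and is abelian modulo $Z\cap K_j$.

If $K_j$ has type $A$, $B$, $C$ or $D$, including ${}^3D_4$, then its dual has no nontrivial isolated element of odd order. So $c_j$ is unipotent, and hence principal by~\cite[21.14]{ce} and~\cite{en}. By Walter's classification~\cite{wa} of the simple groups with abelian Sylow $2$-subgroups,
\begin{equation}\label{sl2}
K_j\cong SL_2(q^{m_j}),\qquad q^{m_j}\equiv\pm3\pmod8,\qquad Z(K_j)\leq Z.
\end{equation}
For the other types we have Proposition~\ref{quoted}(v). This leaves three cases.

\medskip
\emph{Case 1: every $c_j$ has defect zero.} This includes the case $u=0$. As $\tM^F/[\tM,\tM]^F$ is abelian, the reduction of~\cite{kp} shows that $\tilde c$ is basic Morita equivalent to a block of a nilpotent group. So every block of $\tG^F$ covering $\hat b$ is nilpotent. Since $b$ is not nilpotent, (\ref{split}) shows that the type is $A$ or $E_6$. Let $\tilde L/L$ be the stabilizer of $b$ in the odd part of $(\tG^F/Z)/L$, and put $\tilde G=\tilde L\rtimes R$. All blocks of $\tilde L$ and of $\tilde G$ covering $b$ are nilpotent.

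We argue as in~\cite[Lemma 3.7]{zz}. Since $\Br_D(b)\neq0$, some block $\tilde B$ of $\tilde G$ covering $b$ has $\Br_D(\tilde B)\neq0$. As $[\tilde G:G]$ is odd, $D$ is a defect group of $\tilde B$. The Brauer correspondent of $\tilde B$ in $LN_{\tilde G}(D)$ has trivial inertial quotient, so is nilpotent, and it covers the block $B$ of the normal subgroup $LD$. By Proposition~\ref{quoted}(iii), $B$ is basic Morita equivalent to its Brauer correspondent.

It remains to show that the inertial quotient $E$ of $B$ is cyclic, for then $B$ is basic Morita equivalent to $\cO(D\rtimes E)$. By Proposition~\ref{index2}, $E\cong N_L(P,e)/C_L(P)$ for a maximal $b$-subpair $(P,e)$. This group permutes the blocks of $C_{\tilde L}(P)$ covering $e$. It does so freely, because these belong to subpairs of nilpotent blocks of $\tilde L$. The action commutes with the transitive action of the cyclic group $\Hom(\tilde L/L,k^\times)$. Hence $E$ is cyclic.

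\medskip
\emph{Case 2: some $K_j$ has type $E_7$ and $c_j$ has defect group $Q_8$.} Then $Z\neq1$, so $\bG^F=K_j$ and $P$ is a Klein four group. Since $q\equiv\pm3\pmod8$, the Sylow $2$-subgroup of $\Out(L)$ is generated by a diagonal automorphism. By (2) and Proposition~\ref{quoted}(v), this is not induced by $G$. So $B$ is good by (1) and (3).

\medskip
\emph{Case 3: $K_1$ is as in (\ref{sl2}).} Then $Z\neq1$, so $\bG$ has type $A$, $B$, $C$, $D$ or $E_7$. No Levi subgroup of such a group has both a component of type $A_1$ and an exceptional component, so (\ref{sl2}) holds for all $j$. Hence $C_{\tG^*}(s)=\tM^*$, and $\tilde c$ is the twist of the principal block by a linear character of odd order. In particular $\tilde P$ is a Sylow $2$-subgroup of $\tM^F$. By (\ref{sl2}), $m=m_1$ is odd and $q$ is an odd power of the characteristic.

We claim that $G$ induces only inner-diagonal automorphisms. By the condition on $q$, there is nothing to prove unless the type is $A_{n-1}$ with $n\geq3$ or $D_n$ with $n\geq4$. In these types, the central involution of $K_1$ is $z=\prod_{i=1}^m\alpha_i^\vee(-1)$ for pairwise orthogonal simple roots $\alpha_i$. It is central in $\bG$, so in the usual coordinates all entries of $\sum_i\alpha_i$ have the same parity. If both $e_{n-1}-e_n$ and $e_{n-1}+e_n$ were among the $\alpha_i$, this would force $m=2$. So the $\alpha_i$ have disjoint supports, and $n=2m$. The same holds for every $K_j$, so $u=1$. In particular the type is not $D_4$. Modulo inner-diagonal automorphisms, the only nontrivial automorphism of $2$-power order is therefore the graph automorphism $\gamma$.

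In type $D_n$, the element $z$ acts as $-1$ on the natural module, so it is moved by $\gamma$. But $\langle z\rangle$ is the derived subgroup of the defect group $\tilde P\cap\bG^F$ of $\hat b$, so $z$ is fixed by every automorphism stabilizing $\hat b$. In type $A_{n-1}$, the element $s$ has $m$ distinct eigenvalues, permuted transitively by $F$. If $R$ induced $\gamma$ modulo inner-diagonal automorphisms, then $s$ would be conjugate to $s^{-1}$, as $\tilde b$ is $R$-stable. Since $m$ is odd, some eigenvalue would be its own inverse, and so equal to $1$. This would force $m=1$ and $n=2$. The claim is proved.

Since $\tM$ has connected centre, $\tM^F$ maps onto $PGL_2(q^m)$. So $\tilde P$ maps onto a dihedral group of order $8$, and $\tilde P\cap K_1$ maps onto a Klein four subgroup. By (2), applied to $Y=\bG^F\tilde P/Z$, the image $\bar G$ of $G$ in $\Out(L)$ is a proper subgroup of the Sylow $2$-subgroup of the group of outer diagonal automorphisms. This Sylow subgroup has order at most four in type $D$. It has order two in the other types, where we note that $n\equiv2\pmod4$ in type $A_{n-1}$. So $|\bar G|\leq2$, and $\bar G=1$ in type $A$.

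In type $A$ we have $\tG^F=GL_{2m}(\epsilon q)$ and $\tM^F=GL_2(\epsilon q^m)$ for some $\epsilon=\pm1$. The index of $K_1$ in $\tM^F\cap\bG^F$ is $(q^m-\epsilon)/(q-\epsilon)$, which is odd. Hence $P$ is a Klein four group, and $B$ is good by (1) and (3).

In the remaining types (\ref{split}) holds, and $G_0=\bG^F\tilde P$ because $\tG^F=\bG^F\tM^F$. Choose $d\in D$ whose image generates $\bar G$, and a $2$-element $y\in G_0/Z$ inducing the same automorphism of $L$. Put $Y=L\langle y\rangle$. By (2) the block $b$ of $Y$ has abelian defect groups. Discard the direct factor $Z_0$, and apply parts (i) and (ii) of Lemma~\ref{descent} in turn to the bimodule of Proposition~\ref{br}. We find that the block $b$ of $Y$ is basic Morita equivalent to a twist by a linear character of the principal block of
\[T=Y\cap(\tM^F/Z).\]
So $T$ has abelian Sylow $2$-subgroups. By (\ref{sl2}) it has a normal subgroup $\prod_jPSL_2(q^{m_j})$ with abelian quotient. It induces inner-diagonal automorphisms on each factor, and these are inner because $PGL_2(q^{m_j})$ has nonabelian Sylow $2$-subgroups. Hence $T$ is the direct product of the $PSL_2(q^{m_j})$ and an abelian group. By Proposition~\ref{quoted}(i), the block $b$ of $Y$ is good.

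Finally, let $R_0$ be a cyclic group of order $\max\{|d|,|y|\}$, with a generator acting on $L$ as $d$ and $y$ do. Then $L\rtimes R_0$ embeds in $Y\times R_0$ as a normal subgroup of $2$-power index. Also $G=L\langle d\rangle C$ is a quotient of $(L\rtimes R_0)\times C$. The kernel meets the derived subgroup $L$ trivially, so is central. By Lemma~\ref{closure}, $B$ is good.
\end{proof}

\section{Proof of the main theorem}\label{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Propositions~\ref{puig}(ii) and~\ref{unique}, we need only show that $B$ is basic Morita equivalent to some $B(E,\Sigma,\alpha)$. The Fong--Reynolds and K\"ulshammer--Puig reductions are basic, so by~\cite[Proposition 6.1]{ae} we may suppose the following. Every block of a normal subgroup covered by $B$ is $G$-stable, and if such a block is nilpotent, then the subgroup lies in $Z(G)O_2(G)$. In particular $Z=O_{2'}(G)$ is central.

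Let $L_1,\dots,L_t$ be the components of $G$, where $t\geq0$, and put
\[N=F^*(G)=Z\,O_2(G)L_1\cdots L_t.\]
Let $b$ be the block of $N$ covered by $B$, and let $b_i$ be the block of $L_i$ covered by $b$. Then $P_i=D\cap L_i$ is a defect group of $b_i$.

We first describe $G/N$, as in~\cite[Theorem 2.1]{zz}. No $b_i$ is nilpotent, since otherwise $B$ would cover a nilpotent block of the normal closure of $L_i$. So $P_i\not\leq Z(L_i)$, and hence $C_G(D)$ normalizes each $L_i$. As $O_2(G)\leq D$, the normal subgroup
\[G_1=C_G(O_2(G))\cap\bigcap_iN_G(L_i)\]
contains $C_G(D)$ and $N$. By the Frattini argument for maximal subpairs, $G/G_1$ is a quotient of the inertial quotient of $B$, so has odd order. Also $G_1/N$ embeds in $\prod_i\Out(L_i)$. Hence $G/N$ is solvable.

By~\cite[Lemma 2.4]{ea19}, $DN/N$ is a Sylow $2$-subgroup of $G/N$. It is abelian, so $G/N$ has $2$-length at most one. Thus $H/N=O^{2'}(G/N)$ has a normal $2$-complement $N_1/N$, and $H=N_1D$.

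We next show that the block $b$ of $ND$ is good; the passage to a direct product is as in~\cite[Proposition 2.3]{zz}. Since $\Br_D(B)\neq0$, we have $\Br_D(b)\neq0$ and $\Br_D(b_i)\neq0$. Comparing orders, $D$ is a defect group for the block $b$ of $ND$, and $P_i\times D$ is a defect group for the block $b_i$ of the semidirect product $L_i\rtimes D$. The latter block is good by Proposition~\ref{component}. The group
\[G_2=(L_1\times\cdots\times L_t)\rtimes D\]
embeds in $D\times\prod_i(L_i\rtimes D)$ as a normal subgroup of $2$-power index, with $D$ placed diagonally. By Lemma~\ref{closure}, its block $b_1\otimes\cdots\otimes b_t$ is good.

Multiplication gives an epimorphism $Z\times G_2\to ND$, and we check that the kernel is central. An element $(z,x_1,\dots,x_t,d)$ of the kernel acts trivially on each $L_i$. We have
\[d\in D\cap ZL_1\cdots L_t=P_1\cdots P_t,\]
the equality holding because both sides are defect groups of the same block. So $x_i\in P_iZ(L_i)\leq P_iZ$, which is centralized by $D$. Hence the kernel is central, and the block $b$ of $ND$ is good by Lemma~\ref{closure}(iii).

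By Proposition~\ref{index2}, $D$ acts on $\cO Nb$ by inner automorphisms. So does $H$, being generated by $N$ and the conjugates of $D$. By Lemma~\ref{inner}, the block of $H$ covered by $B$ is basic Morita equivalent to the block $b$ of $ND$, so is good. It is $G$-stable and $[G:H]$ is odd, so Proposition~\ref{odd} completes the proof.
\end{proof}

For the corollary we need the equivariant form of Brou\'e's conjecture for $SL_2(2^n)$ and $J_1$. The complexes are due to Okuyama~\cite{ok} and to Gollan and Okuyama~\cite{go}; for their equivariance see~\cite{ma03}. They are the ones used for principal blocks in the proof of~\cite[Theorem 4.36]{cr}.

\begin{proposition}\label{okuyama}
Let $S$ be $SL_2(2^n)$ or $J_1$, with Sylow $2$-subgroup $P$. Let $A$ be the group of field automorphisms of $S$ of odd order, which is trivial for $J_1$. Then there is a splendid Rickard complex between the principal blocks of $kS$ and $kN_S(P)$ which extends to a complex of modules for $(S\times N_S(P))\rtimes\Delta A$.
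\end{proposition}

\begin{proof}[Proof of Corollary~\ref{broue}]
Splendid Rickard complexes lift from $k$ to $\cO$ by~\cite[5.2]{ri96}, so we work over $k$.

First consider the block $B'=B(E,\Sigma,\alpha)$ of $\hat G=N_\Sigma\rtimes\hat X$. The stabilizer of $S_i$ in $X$ acts on it through the group $A_i$ of Proposition~\ref{okuyama}. After changing the identifications between isomorphic factors by field automorphisms, we may therefore suppose that $X$ acts on $\prod_iS_i$ through a product of wreath products of the $A_i$ with symmetric groups. Let $C_i$ be the complex of Proposition~\ref{okuyama} for $S_i$, the same one being used for isomorphic factors. Then
\[kQ\otimes C_1\otimes\cdots\otimes C_t\]
is a splendid Rickard complex between the principal blocks of $N_\Sigma$ and $D\rtimes E_\Sigma$. It extends to $(N_\Sigma\times(D\rtimes E_\Sigma))\rtimes\Delta\hat X$, with $\Delta Z$ acting trivially. Since $|\hat X|$ is odd, inducing to $\hat G\times N_{\hat G}(D)$ gives a splendid Rickard complex between the sums of the blocks covering these principal blocks, by~\cite[Theorem 3.4]{ma96}. Multiplying by $e_\zeta$, we obtain one between $B'$ and its Brauer correspondent $c'$.

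Now let $B$ be any block with abelian defect group $D$, and let $c$ be its Brauer correspondent. By Theorem~\ref{main}, $B$ is basic Morita equivalent to some $B'$ as above. Identify their defect groups by means of a vertex. By Proposition~\ref{puig}(iii), $B$ and $B'$ are splendidly Rickard equivalent. By Proposition~\ref{puig}(ii), $c$ and $c'$ have the same source algebra. Compose the three equivalences from $B$ to $B'$, from $B'$ to $c'$ and from $c'$ to $c$. Every conjugation in $\hat G$ between subgroups of $D$ is induced by an element of $E$, and so by an element of $N_G(D)$. By Mackey's formula the terms of the composite are relatively $\Delta D$-projective $2$-permutation modules, as required.
\end{proof}

\end{document}
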